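# Cycles of the inverse-square interchange process and its associated spin chain

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the interchange process on $\mathbb Z$ with rates $|x-y|^{-2}$. Its underlying random walk is marginally recurrent and its links percolate at large times, so it is the long-range counterpart of the planar case of Tóth's conjecture. By triangularizing the auxiliary operator of the Sutherland model and applying the freezing trick, we compute the law of the cycle lengths in closed form. It follows that all cycles are finite at all times. This settles the recurrent half of the conjecture for power-law rates in one dimension. The cycles stay finite when a drift is added, although their tail then decays only as $(\log\ell)^{-1/2}$. We also solve the model with an arbitrary real weight $\theta>0$ per cycle. On a ring of $N$ sites, macroscopic cycles appear at time $(2\theta/\pi^2)\log N$ and follow the Poisson–Dirichlet law.

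## 1. Introduction

The Sutherland model [1] and the Haldane–Shastry (HS) spin chain [2,3] are among the few many-body systems with long-range interactions whose spectra are completely known. They are related by Polychronakos's freezing trick [4]. At strong coupling the particles settle at their equilibrium positions, and the partition function of the chain becomes the quotient of those of the spin and scalar dynamical models [5].

In their treatment of the $D_N$ root system, Basu-Mallick, Finkel and González-López [6] organize this computation around a *scalar* differential-difference operator of the kind used in Ref. [7]. They define it on the whole Weyl orbit of the configuration space and show that it is triangular in a basis of exponentials. The spins enter only afterwards, through a count of symmetry types. We shall freeze such an operator without attaching any spins to it. What remains is the generator of a random walk on the Weyl group, and the freezing trick then computes probabilities.

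For the symmetric group this random walk is the interchange process, introduced by Harris [8]. Each site carries a particle, and the particles at $x$ and $y$ are exchanged at a rate $J(x,y)$. Tóth [9] related the cycles of the resulting permutation, weighted by a factor $\theta=2$ each, to the magnetization of the quantum Heisenberg ferromagnet. His conjecture for the unweighted process on $\mathbb Z^d$, as formulated in Ref. [10], follows the dichotomy between recurrence and transience. For $d=2$ all cycles should be finite at all times, while for $d\ge3$ infinite cycles should occur at large times. There has been much progress on the existence of long cycles. They have been found on trees [11,12], on the complete graph [13] and on $\mathbb Z^d$ with $d\ge5$ [10], and a recent preprint establishes the spontaneous magnetization of the ferromagnet for $d\ge3$ [14].

Less is known on the recurrent side. For $\theta=2,3,\dots$ one can use the Mermin–Wagner argument, which extends to long-range couplings [15,16]. That argument needs a spin space of dimension $\theta$ with a nontrivial continuous symmetry, so it says nothing about the interchange process itself ($\theta=1$) or about non-integer $\theta$. In these cases finiteness of the cycles is proved by comparison with the percolation of the *links*, i.e., of the pairs that have been exchanged. Refinements of this comparison separate the two thresholds [17,18], but do not reach arbitrarily large times.

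The same obstacle appears on $\mathbb Z$ with rates $|x-y|^{-\alpha}$, for which the walk is recurrent exactly when $\alpha\ge2$. If $\alpha>2$, or if $\alpha=2$ and the time $\beta$ is at most $1$, the links do not percolate [19] and the cycles are finite for that reason. If $\alpha=2$ and $\beta$ is large, the links do percolate [20], while the Green function of the walk diverges only logarithmically. Both features are shared with the square lattice. To the best of our knowledge, finiteness of the cycles at all times has not been proved for any translation-invariant interchange process whose links percolate.

Here we settle the remaining case $\alpha=2$ by computing the distribution of the cycle lengths exactly. We do the same in the presence of a drift, and for every real weight $\theta>0$. We also determine the time of order $\log N$ at which macroscopic cycles appear on a ring, and show that they have the Poisson–Dirichlet law expected for models of this kind [21]. Such a transition is predicted for the planar process [10, Section 1.3], and is known for the permutations of the ideal Bose gas [22]. Our method relies on the exact form of the rates, and does not decide the planar conjecture itself.

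The closest earlier work is that of Enciso, Finkel and González-López [23], who computed the partition function of the $\mathrm{su}(m)$ HS chain in a magnetic field, building on Refs. [5,24]. Without drift, our finite-volume identity (4.6) is equivalent to their formula (see Remark 2). What is new is its use as a probability law, and the results I–IV stated in Section 2. For integer $\theta$ the free energy of the chain is also known [23,25,26]. On the probabilistic side, Alon and Kozma [27] used characters to find the probability of a single cycle of full length on any finite graph. White [28] used mixtures of uniform permutations of blocks in his study of random transpositions.

Section 2 defines the models and states the results. In Section 3 we triangularize the auxiliary operator and restrict it to the equilibrium configurations. In Section 4 we give an algebraic form of the freezing trick, which yields the law of the cycle type on a ring. Section 5 treats the process on the line, and Section 6 the weighted model. Section 7 lists some questions that remain open.

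## 2. The models

Let $V$ be a countable set with symmetric rates $J(x,y)\ge0$ satisfying $\sup_x\sum_yJ(x,y)<\infty$. Each pair $\{x,y\}$ carries an independent Poisson process of rate $J(x,y)$ on $[0,\beta]$, whose points are the links. A particle starts at each site and crosses every link that it meets. We denote by $\sigma(x)$ the position at time $\beta$ of the particle that started at $x$. Followed forwards or backwards in time, each trajectory is a random walk with finitely many jumps. Hence $\sigma$ is almost surely a permutation of $V$.

The model on the *line* is given by
$$
V=\mathbb Z,\qquad J(x,y)=(x-y)^{-2}, \tag{2.1}
$$
and its law is denoted by $\mathbb P$. The model on the *ring*, with law $\mathbb P_N$ and expectation $\mathbb E_N$, is its periodization
$$
V=\mathbb Z/N\mathbb Z,\qquad J_N(x,y)=\sum_{n\in\mathbb Z}(x-y+nN)^{-2}=\frac{\pi^2}{N^2\sin^2\big(\pi(x-y)/N\big)}. \tag{2.2}
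$$
We identify the permutations of the ring with $S_N$. On functions $F:S_N\to\mathbb C$ define
$$
(\mathcal HF)(\xi)=\sum_{x<y}J_N(x,y)\big[F(\xi)-F((x\,y)\xi)\big],
\qquad\text{so that}\qquad
(e^{-\beta\mathcal H}F)(\xi)=\mathbb E_N F(\sigma\xi). \tag{2.3}
$$
Thus $\mathcal H$ is the ferromagnetic HS Hamiltonian in the regular representation of $S_N$.

Let $c(w)$ be the number of cycles of $w\in S_N$, and $c_\ell(w)$ the number of those of length $\ell$. For $\theta>0$ the *weighted model* is
$$
\mathbb P_{N,\theta}(\sigma=w)=\frac{\theta^{c(w)}\,\mathbb P_N(\sigma=w)}{\mathbb E_N\,\theta^{c(\sigma)}}. \tag{2.4}
$$
When $\theta$ is an integer, the denominator is the partition function of the $\mathrm{su}(\theta)$ HS chain.

Let $\tau(x)=x+1$. For $v\in\mathbb Z$ we denote by $L_v\in\{1,2,\dots,\infty\}$ the length of the cycle of $\tau^v\sigma$ through $0$, and we write $L=L_0$. Our results are expressed in terms of the dispersion relation
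$$
\varepsilon(s)=2\pi^2s(1-s).
$$

**I. The line.** *For every $\beta>0$ and every integer $\ell\ge0$,*
$$
\mathbb P(L>\ell)=\int_0^1\big(1-e^{-\beta\varepsilon(s)}\big)^\ell\,ds. \tag{2.5}
$$
*In particular, almost surely all the cycles of $\sigma$ are finite.*

**II. The line with a drift.** *For every $\beta>0$ and every integer $v\ne0$, almost surely all the cycles of $\tau^v\sigma$ are finite, and*
$$
\mathbb P(L_v>\ell)\sim\frac{|v|}{\sqrt{2\beta\log\ell}}\qquad(\ell\to\infty). \tag{2.6}
$$

**III. The weighted model.** *For all real $\theta,\beta>0$ and every integer $\ell\ge0$,*
$$
\lim_{N\to\infty}\mathbb P_{N,\theta}(L>\ell)=\int_0^1\big(1-e^{-\beta\varepsilon(s)/\theta}\big)^\ell\,ds. \tag{2.7}
$$

**IV. Macroscopic cycles.** *Let $\theta>0$, and let $\beta=\beta_N>0$ satisfy $\beta_N/\log N\to b\in[0,\infty]$. Set*
$$
\varrho=\begin{cases}0,& b\le 2\theta/\pi^2,\\[1mm] \sqrt{1-\dfrac{2\theta}{\pi^2b}},& b>2\theta/\pi^2.\end{cases} \tag{2.8}
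$$
*Under $\mathbb P_{N,\theta}$, the cycle lengths in decreasing order, divided by $N$, converge in finite-dimensional distributions to $(\varrho X_1,\varrho X_2,\dots)$. Here $(X_i)$ has the Poisson–Dirichlet law $\mathrm{PD}(\theta)$.*

## 3. Spectrum of the dynamical model

### 3.1. The auxiliary operator

The $A_{N-1}$ analog of the auxiliary operator of Ref. [6] is
$$
H'=-\sum_i\partial_{x_i}^2+2a\sum_{i<j}\sin^{-2}(x_i-x_j)\,(a-K_{ij}),
$$
where $K_{ij}$ exchanges the $i$-th and $j$-th variables. Put $\Phi=\prod_{i<j}|\sin(x_i-x_j)|^a$, $z_j=e^{2\mathrm ix_j}$ and $\partial_j=\partial/\partial z_j$. Up to an additive constant, $\Phi^{-1}H'\Phi$ equals $4\sum_i(z_i\partial_i)^2+4a\mathcal D$, where
$$
\mathcal D=\sum_{i<j}\mathcal D_{ij},\qquad
\mathcal D_{ij}=\frac{z_i+z_j}{z_i-z_j}\,(z_i\partial_i-z_j\partial_j)-\frac{2z_iz_j}{(z_i-z_j)^2}\,(1-K_{ij}). \tag{3.1}
$$
The operator $\mathcal D$ is therefore the part of $H'$ that dominates as $a\to\infty$. From now on we work directly with $\mathcal D$ on the polynomial ring $\mathbb C[z]=\mathbb C[z_1,\dots,z_N]$, so no limit in $a$ will have to be justified.

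For $w\in S_N$ and $\omega=e^{2\pi\mathrm i/N}$, let
$$
(K_wf)(z)=f(z_{w(1)},\dots,z_{w(N)}),\qquad (Tf)(z)=f(\omega z_1,\dots,\omega z_N).
$$

### 3.2. Triangularization of $\mathcal D$

We claim that, for every monomial $z^{\mathbf n}=z_1^{n_1}\cdots z_N^{n_N}$,
$$
\mathcal Dz^{\mathbf n}=E(\mathbf n)\,z^{\mathbf n}+\text{lower terms},\qquad E(\mathbf n)=\sum_{i<j}|n_i-n_j|. \tag{3.2}
$$
By lower terms we mean a linear combination of monomials of the same degree with a strictly smaller value of $\sum_in_i^2$.

Indeed, since $\mathcal D_{ij}=\mathcal D_{ji}$, in computing $\mathcal D_{ij}z^{\mathbf n}$ we may assume that $d=n_i-n_j\ge0$. With $\zeta=z_j/z_i$ we have $K_{ij}z^{\mathbf n}=\zeta^dz^{\mathbf n}$, and hence
$$
\frac{\mathcal D_{ij}z^{\mathbf n}}{z^{\mathbf n}}
=d\,\frac{1+\zeta}{1-\zeta}-\frac{2\zeta(1-\zeta^d)}{(1-\zeta)^2}
=d+2\sum_{k=1}^d\frac{\zeta-\zeta^k}{1-\zeta}
=d+2\sum_{r=1}^{d-1}(d-r)\zeta^r. \tag{3.3}
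$$
The factor $\zeta^r$ replaces $(n_i,n_j)$ by $(n_i-r,n_j+r)$. This lowers the sum of the squares by $2r(d-r)>0$, which proves Eq. (3.2). In particular, $\mathcal D$ preserves each finite-dimensional space $\mathbb C[z]_n$ of homogeneous polynomials of degree $n$, so that $e^{-t\mathcal D}$ is well defined.

Let $e_1,\dots,e_N$ be the elementary symmetric polynomials. Their exponents differ by at most one, so the last sum in Eq. (3.3) is empty and $\mathcal De_k=k(N-k)e_k$. The first term of $\mathcal D_{ij}$ is a derivation. The second one annihilates symmetric polynomials and commutes with multiplication by them. Therefore
$$
\mathcal D(e_kf)=e_k\big(\mathcal D+k(N-k)\big)f,\qquad f\in\mathbb C[z]. \tag{3.4}
$$

### 3.3. Restriction to the equilibrium configurations

In equilibrium the particles occupy the $N$-th roots of unity. We keep the whole Weyl orbit of this configuration, and associate with $f\in\mathbb C[z]$ the function
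$$
\hat f(\xi)=f\big(\omega^{\xi(1)},\dots,\omega^{\xi(N)}\big),\qquad \xi\in S_N.
$$
The $N!$ points of the orbit are distinct, so every function on $S_N$ is of this form. We shall show that
$$
\widehat{K_wf}(\xi)=\hat f(\xi w),\qquad \widehat{Tf}(\xi)=\hat f(\tau\xi),\qquad \widehat{\mathcal Df}=\frac{N^2}{2\pi^2}\,\mathcal H\hat f. \tag{3.5}
$$

The first two identities follow from the definitions. For the third, note that on the orbit the coefficient of $z_i\partial_i$ in $\mathcal D$ is
$$
\sum_{j\ne i}\frac{z_i+z_j}{z_i-z_j}=\sum_{r=1}^{N-1}\frac{1+\omega^r}{1-\omega^r}=0,
$$
because the summand changes sign under $r\mapsto N-r$. Only the exchange terms remain. If $x=\xi(i)$ and $y=\xi(j)$, then
$$
-\frac{2z_iz_j}{(z_i-z_j)^2}=\frac1{2\sin^2(\pi(x-y)/N)}=\frac{N^2}{2\pi^2}J_N(x,y),\qquad \xi\,(i\,j)=(x\,y)\,\xi.
$$
Comparison with Eq. (2.3) gives the third identity.

## 4. Partition function and cycle type

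Fix $w\in S_N$ and $v\in\mathbb Z$, and consider the operator
$$
G=K_w\,e^{-t\mathcal D}\,T^v,\qquad t=2\pi^2\beta/N^2.
$$
By Eqs. (2.3) and (3.5) we have $\widehat{Gf}=\hat G\hat f$, where $(\hat GF)(\xi)=\mathbb E_NF(\tau^v\sigma\xi w)$. The trace of $\hat G$ plays the role of the chain's partition function. Let $[w]$ be the conjugacy class of $w$, which contains $w^{-1}$. Then
$$
\operatorname{tr}\hat G=\sum_{\xi\in S_N}\mathbb P_N\big(\tau^v\sigma=\xi w^{-1}\xi^{-1}\big)=\frac{N!}{|[w]|}\,\mathbb P_N\big(\tau^v\sigma\in[w]\big). \tag{4.1}
$$

We introduce the notation
$$
q(s)=e^{-\beta\varepsilon(s)+2\pi\mathrm ivs},\qquad q_k=q(k/N),
$$
so that $q_0=q_N=1$. Equation (3.4) and the homogeneity of $e_k$ give
$$
G(e_kf)=q_k\,e_k\,Gf. \tag{4.2}
$$
The partition functions of the dynamical model and of its scalar version are the formal power series
$$
Z(u)=\sum_{n\ge0}u^n\operatorname{tr}\big(G|_{\mathbb C[z]_n}\big),\qquad Z_{\rm sc}(u)=\prod_{k=1}^N(1-u^kq_k)^{-1}.
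$$
The freezing trick is the statement that *$Z/Z_{\rm sc}$ is a polynomial in $u$, and*
$$
\operatorname{tr}\hat G=\frac{Z(u)}{Z_{\rm sc}(u)}\bigg|_{u=1}. \tag{4.3}
$$

To prove it, recall that the $e_k$ are algebraically independent, and that $\mathbb C[z]$ is a free module over $\mathbb C[e_1,\dots,e_N]$ with a basis of $N!$ homogeneous polynomials $\varphi_r$. One may take the monomials with $0\le n_i\le N-i$ [29]. Write
$$
G\varphi_r=\sum_{r'}g_{r'r}\,\varphi_{r'},\qquad g_{r'r}\in\mathbb C[e_1,\dots,e_N].
$$
Since $G$ preserves degrees, each diagonal coefficient $g_{rr}$ is a constant.

The products $e_1^{m_1}\cdots e_N^{m_N}\varphi_r$ form a linear basis of $\mathbb C[z]$. By Eq. (4.2), the corresponding diagonal entries of $G$ are $q_1^{m_1}\cdots q_N^{m_N}g_{rr}$. Hence
$$
Z(u)=Z_{\rm sc}(u)\sum_rg_{rr}\,u^{\deg\varphi_r}.
$$
On the other hand, symmetric polynomials are constant on the orbit. The $N!$ functions $\hat\varphi_r$ therefore span the space of functions on $S_N$, and so form a basis of it. In this basis $\hat G$ has diagonal entries $g_{rr}$. This establishes Eq. (4.3).

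We next evaluate $Z$ in the basis of monomials. The operator $K_w$ permutes them without changing $\sum_in_i^2$, so the lower terms in Eq. (3.2) do not contribute to the trace. Thus
$$
Z(u)=\sum_{\mathbf n:\ K_wz^{\mathbf n}=z^{\mathbf n}}(u\,\omega^v)^{n_1+\dots+n_N}\,e^{-tE(\mathbf n)}. \tag{4.4}
$$
Let $\nu_1\ge\dots\ge\nu_N$ be the decreasing rearrangement of $\mathbf n$, and put $m_k=\nu_k-\nu_{k+1}$, with $\nu_{N+1}=0$. Then
$$
\sum_in_i=\sum_kk\,m_k,\qquad E(\mathbf n)=\sum_kk(N-k)\,m_k,
$$
so the summand in Eq. (4.4) is $\prod_k(u^kq_k)^{m_k}$.

A set $D\subset\{1,\dots,N-1\}$ divides $\{1,\dots,N\}$ into consecutive *blocks*, with a *cut* between $k$ and $k+1$ for each $k\in D$. Let $S_D\subset S_N$ be the subgroup preserving every block. The stabilizer of $(\nu_1,\dots,\nu_N)$ is $S_D$, with $D=\{k<N:m_k>0\}$. The number of its rearrangements fixed by $w$ is therefore
$$
\frac{\#\{g\in S_N:\ g^{-1}wg\in S_D\}}{|S_D|}=\frac{N!}{|[w]|}\,\frac{|[w]\cap S_D|}{|S_D|}.
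$$
Summing the geometric series over the $m_k$, we obtain
$$
Z(u)=\frac{N!}{|[w]|}\,\frac1{1-u^N}\sum_D\frac{|[w]\cap S_D|}{|S_D|}\prod_{k\in D}\frac{u^kq_k}{1-u^kq_k}. \tag{4.5}
$$
Equations (4.1), (4.3) and (4.5) now yield
$$
\mathbb P_N\big(\tau^v\sigma\in[w]\big)=\sum_DW(D)\,\frac{|[w]\cap S_D|}{|S_D|},\qquad
W(D)=\prod_{k\in D}q_k\prod_{\substack{1\le k<N\\k\notin D}}(1-q_k). \tag{4.6}
$$

When $v=0$ the numbers $q_1,\dots,q_{N-1}$ lie in $(0,1)$, and Eq. (4.6) has the following meaning. *Cut $\{1,\dots,N\}$ at each position $k$ independently with probability $e^{-\beta\varepsilon(k/N)}$, and permute each block uniformly and independently. The cycle type of the result has the same law as that of $\sigma$.*

**Remark 1.** This statement concerns the cycle type only. The index $k$ is a momentum, and the blocks are not sets of sites of the ring.

**Remark 2.** Multiply Eq. (4.6) with $v=0$ by the power-sum symmetric function of the cycle type of $w$, and sum over classes. Each block of size $n$ then contributes the complete symmetric function of degree $n$. The result is the partition function in a magnetic field found in Ref. [23, Section 2]. We have given a direct derivation because we also need $v\ne0$. The comparison of traces over a free module that we used is a standard device in invariant theory; see, e.g., Ref. [30].

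## 5. Cycles on the line

### 5.1. The limit $N\to\infty$

The law of $\tau^v\sigma$ is invariant under conjugation by $\tau$, so that
$$
\mathbb P_N(L_v=\ell)=\frac\ell N\,\mathbb E_N\,c_\ell(\tau^v\sigma).
$$
A uniform permutation of $n$ points has on average $1/\ell$ cycles of length $\ell$ if $n\ge\ell$, and none otherwise. By Eq. (4.6), $N\,\mathbb P_N(L_v=\ell)$ is thus the sum over $D$ of $W(D)$ times the number of blocks of size at least $\ell$.

Such a block begins at $k+1$ exactly when $k\in D\cup\{0\}$, $k\le N-\ell$, and none of $k+1,\dots,k+\ell-1$ is in $D$. Each of the other positions $k'$ contributes a factor $q_{k'}+(1-q_{k'})=1$. Hence
$$
\mathbb P_N(L_v=\ell)=\frac1N\sum_{k=0}^{N-\ell}q_k\prod_{r=1}^{\ell-1}(1-q_{k+r})
\ \xrightarrow[N\to\infty]{}\ \int_0^1q(s)\big(1-q(s)\big)^{\ell-1}ds, \tag{5.1}
$$
where the limit follows from the uniform continuity of $q$ on $[0,1]$.

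We must check that this limit is $\mathbb P(L_v=\ell)$. Fix an integer $M>|v|$, and regard $\Lambda=\{-M,\dots,M\}$ as a subset of both the line and the ring, with $N>2M+1$. Record the links between pairs of points of $\Lambda$ and, for each $x\in\Lambda$, the times of the links joining $x$ to the complement of $\Lambda$. These data consist of finitely many independent Poisson processes on $[0,\beta]$. Their rates on the ring converge to those on the line, since by Eq. (2.2)
$$
J_N(x,y)\to J(x,y),\qquad \sum_{y\ne x}J_N(x,y)=\sum_{r\notin N\mathbb Z}r^{-2}\to\sum_{r\ne0}r^{-2}.
$$
The laws of the data therefore converge in total variation.

Let $A_M$ be the event that the trajectories starting at the $\ell$ points $(\tau^v\sigma)^r(0)$, $0\le r<\ell$, stay within distance $M-|v|$ of the origin. The events $A_M$ and $A_M\cap\{L_v=\ell\}$ are determined by the recorded data, in the same way on the ring and on the line. Consequently
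$$
\limsup_{N\to\infty}\big|\mathbb P_N(L_v=\ell)-\mathbb P(L_v=\ell)\big|\le\mathbb P(A_M^c).
$$
The right-hand side tends to zero as $M\to\infty$, because almost surely every trajectory on the line has finitely many jumps.

Summing Eq. (5.1) over the lengths $1,\dots,\ell$, we conclude that
$$
\mathbb P(L_v>\ell)=\int_0^1\big(1-q(s)\big)^\ell\,ds. \tag{5.2}
$$
For $v=0$ this is Eq. (2.5). Since $\varepsilon\le\pi^2/2$, it implies
$$
\mathbb P(L>\ell)\le\big(1-e^{-\pi^2\beta/2}\big)^\ell,
$$
and hence $\mathbb P(L=\infty)=0$. By translation invariance the same holds at every site. This proves **I**.

**Remark 3.** Equation (2.5) also shows that $L$ is stochastically increasing in $\beta$, that the exponential rate in the last bound is exact, and that the mean of $L$ is $\int_0^1e^{\beta\varepsilon(s)}ds$. For $v=0$ and $\ell=N$, the equality in (5.1) reduces to $N^{-1}\prod_{k<N}(1-q_k)$, which is the formula of Alon and Kozma [27].

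### 5.2. The effect of a drift

Suppose now that $v\ne0$. The function $q$ is then complex and $|1-q|$ exceeds $1$ on part of $[0,1]$, so the decay of (5.2) is not apparent. We shall move the contour to curves on which $q$ is real.

The function $q$ is entire, and can be written as
$$
q(s)=\exp\Big(2\pi^2\beta\big[(s-s_*)^2-s_*^2\big]\Big),\qquad s_*=\frac12-\frac{\mathrm iv}{2\pi\beta}.
$$
As $v$ is an integer, we also have $q(1-\bar s)=\overline{q(s)}$. For $\eta\ge0$ let
$$
R(\eta)=\Big(s_*^2-\frac{\eta}{2\pi^2\beta}\Big)^{1/2},\qquad \operatorname{Re}R>0.
$$
The radicand has the constant nonzero imaginary part $-v/(2\pi\beta)$. Thus $R$ is smooth, and $R(0)=s_*$. The curves
$$
s_-(\eta)=s_*-R(\eta),\qquad s_+(\eta)=1-\overline{s_-(\eta)}
$$
start at $0$ and $1$, respectively, and satisfy $q(s_\pm(\eta))=e^{-\eta}$. Their difference is
$$
\mu(\eta)=s_+(\eta)-s_-(\eta)=2\operatorname{Re}R(\eta).
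$$
We have $\mu(0)=1$ and $\mu'=-(2\pi^2\beta)^{-1}\operatorname{Re}(1/R)<0$. Moreover, $\mu\,|\operatorname{Im}R|=|v|/(2\pi\beta)$ and $|\operatorname{Im}R|\sim\sqrt{\eta/(2\pi^2\beta)}$, so that
$$
\mu(\eta)\sim\frac{|v|}{\sqrt{2\beta\eta}}\qquad(\eta\to\infty). \tag{5.3}
$$

Replace $[0,1]$ in Eq. (5.2) by the path that follows $s_-$ up to $\eta=\eta_0$, crosses horizontally to $s_+(\eta_0)$, and returns along $s_+$. On the horizontal segment $|q|$ increases with $|\operatorname{Re}s-\frac12|$, and hence $|q|\le e^{-\eta_0}\le1$. This segment therefore contributes at most $2^\ell\mu(\eta_0)$ in absolute value. Letting $\eta_0\to\infty$, we obtain
$$
\mathbb P(L_v>\ell)=\int_0^\infty(1-e^{-\eta})^\ell\,\big(-\mu'(\eta)\big)\,d\eta.
$$
Here $-\mu'$ is a probability density and $(1-e^{-\eta})^\ell$ increases with $\eta$. For $0<\delta<1$, splitting the integral at $(1\pm\delta)\log\ell$ gives
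$$
(1-\ell^{-1-\delta})^\ell\,\mu\big((1+\delta)\log\ell\big)\ \le\ \mathbb P(L_v>\ell)\ \le\ e^{-\ell^\delta}+\mu\big((1-\delta)\log\ell\big).
$$
Since $\delta$ is arbitrary, Eq. (2.6) follows from Eq. (5.3). In particular $\mathbb P(L_v=\infty)=0$, and translation invariance completes the proof of **II**.

**Remark 4.** For translation-invariant rates with $\sum_r|r|J(0,r)<\infty$, any nonzero drift produces an infinite cycle. Indeed, only finitely many particles then cross a given bond. Their net flux is $v$, whereas a finite cycle carries no net flux. For the rates (2.1) infinitely many particles cross each bond, and this argument does not apply.

## 6. The weighted model

Throughout this section $v=0$. We denote by $n_1,n_2,\dots$ the sizes of the blocks of $D$.

### 6.1. Thermodynamic limit

Fix $\ell\ge1$ and $\gamma\in\mathbb R$. Give the cycles of length $\ell$ the weight $\theta e^\gamma$, and all other cycles the weight $\theta$. Let $h_n$ be the average over $S_n$ of the product of the weights of the cycles, with $h_0=1$. By the exponential formula,
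$$
h(y)=\sum_{n\ge0}h_ny^n=(1-y)^{-\theta}\exp\Big(\theta(e^\gamma-1)\frac{y^\ell}\ell\Big),\qquad 0\le y<1. \tag{6.1}
$$
Equation (4.6) gives
$$
\mathcal Z_N(\gamma)\equiv\mathbb E_N\big[\theta^{c(\sigma)}e^{\gamma c_\ell(\sigma)}\big]=\sum_DW(D)\prod_ih_{n_i}. \tag{6.2}
$$
The function $h$ increases from $1$ to $\infty$ on $[0,1)$. For $0<p<1$ there is thus a unique $y=y(p,\gamma)\in(0,1)$ with $h(y)=1/p$, and it depends smoothly on $(p,\gamma)$. We shall prove that
$$
\lim_{N\to\infty}\frac1N\log\mathcal Z_N(\gamma)=\int_0^1\psi\big(q(s),\gamma\big)\,ds,\qquad \psi(p,\gamma)=\log\frac{1-p}{y(p,\gamma)}. \tag{6.3}
$$

Consider first an interval of $n$ points in which all the cuts have the same probability $p$, and call $F_n(p)$ the corresponding sum (6.2). The numbers
$$
\varpi_j=\frac p{1-p}\,h_j\,y^j,\qquad j\ge1,
$$
are positive, add up to $1$, and decay exponentially. A division into $r$ blocks has probability $p^{r-1}(1-p)^{n-r}$, so that
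$$
F_n(p)=\frac1p\Big(\frac{1-p}y\Big)^n\ \sum_{r\ge1}\ \sum_{n_1+\dots+n_r=n}\varpi_{n_1}\cdots\varpi_{n_r}.
$$
By the renewal theorem [31, Chapter XIII], the double sum tends to $1/\sum_jj\varpi_j>0$. Hence
$$
\lim_{n\to\infty}\frac1n\log F_n(p)=\psi(p,\gamma). \tag{6.4}
$$

To pass to variable probabilities, choose an integer $\Theta$ such that both cycle weights lie in $[\Theta^{-1},\Theta]$. For $n\ge1$ we have
$$
\Theta^{-n}\le h_n\le\Theta^n,\qquad \frac1{\Theta n}\le h_n\le\binom{n+\Theta-1}n\le(n+1)^\Theta. \tag{6.5}
$$
The second lower bound is the contribution of the $n$-cycles. By the first pair of bounds, $|\psi|\le\log\Theta$.

Take equally spaced points $\delta=s_0<s_1<\dots<s_K=1-\delta$, and add the cuts $\lfloor s_iN\rfloor$ to $D$ in the product $\prod_ih_{n_i}$. By the second pair of bounds in (6.5), this changes $\log\mathcal Z_N$ by $O(K\log N)$. Since the cuts are independent, the modified sum factorizes over $K+2$ intervals. The two extreme intervals contribute $O(\delta N)$ to its logarithm.

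In the $i$-th inner interval, replace every $q_k$ by $q(s_i)$. This changes the logarithm of the whole sum by at most $N\Delta_K$, where $\Delta_K$ is the largest oscillation of $\log q$ or $\log(1-q)$ on any of the intervals $[s_{i-1},s_i]$. For fixed $\delta$ we have $\Delta_K\to0$ as $K\to\infty$. We now apply Eq. (6.4) to each inner interval, and let $N\to\infty$, $K\to\infty$ and $\delta\to0$ in this order. This proves Eq. (6.3).

Since $0\le c_\ell\le n$ on $S_n$, Eq. (6.4) shows that $|\partial_\gamma\psi|\le1$. The integral in Eq. (6.3) can therefore be differentiated under the integral sign. The functions $N^{-1}\log\mathcal Z_N$ are convex in $\gamma$ and converge to a differentiable limit, so their derivatives converge as well.

At $\gamma=0$ we have $y=1-p^{1/\theta}$. Differentiating $\log h(y)=-\log p$ with respect to $\gamma$ at this point gives
$$
\frac{\theta\,\partial_\gamma y}{1-y}+\frac{\theta y^\ell}\ell=0,\qquad\text{so that}\qquad \partial_\gamma\psi=-\frac{\partial_\gamma y}y=\frac{(1-y)y^{\ell-1}}\ell.
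$$
By rotation invariance we finally obtain
$$
\mathbb P_{N,\theta}(L=\ell)=\frac\ell N\,\partial_\gamma\log\mathcal Z_N\big|_{\gamma=0}
\ \xrightarrow[N\to\infty]{}\ \int_0^1q(s)^{1/\theta}\big(1-q(s)^{1/\theta}\big)^{\ell-1}ds.
$$
Summation over the lengths $1,\dots,\ell$ yields Eq. (2.7), which proves **III**.

**Remark 5.** The limiting law of $L$ depends on $\theta$ and $\beta$ only through $\beta/\theta$. For $\theta=2$ its mean is $\int_0^1e^{\beta\varepsilon(s)/2}ds$. Up to the factor $\beta$, this is the zero-field susceptibility of the spin $1/2$ HS chain obtained in Ref. [23], as expected from Tóth's representation.

### 6.2. Macroscopic cycles

We now set $\gamma=0$, so that $h_n=\binom{n+\theta-1}n$. For $n\ge1$ this lies between two positive multiples of $n^{\theta-1}$. By Eq. (4.6), the cycle type under $\mathbb P_{N,\theta}$ can be sampled in two steps. First choose $D$ with probability
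$$
Q(D)\ \propto\ \prod_{k\in D}\lambda_k\prod_ih_{n_i},\qquad \lambda_k=\frac{q_k}{1-q_k}.
$$
Then permute the blocks independently according to the Ewens law, i.e., with probability proportional to $\theta^{c(w)}$.

If a new cut $k\notin D$ divides a block of size $n$ into parts of sizes $j$ and $n-j$, then
$$
r(D,k)\equiv\frac{Q(D\cup\{k\})}{Q(D)}=\lambda_k\,\frac{h_jh_{n-j}}{h_n}. \tag{6.6}
$$
Assume that $\beta_N/\log N\to b$. Fix $0<s'<s''<1$, and let $I$ be the set of integers in $[s'N,s''N]$. In what follows $C$ and $\delta$ denote positive constants independent of $N$, and $N$ is large.

Suppose first that $b\,\varepsilon>\theta$ on $[s',s'']$. We claim that $Q(D\cap I\ne\emptyset)\to0$. Indeed, in this case $\lambda_k\le N^{-\theta-\delta}$ for $k\in I$. By Eq. (6.1), every block satisfies
$$
\sum_{j=1}^{n-1}\frac{h_jh_{n-j}}{h_n}\le\frac1{h_n}\binom{n+2\theta-1}n\le CN^\theta.
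$$
The positions in $I\setminus D$ lie inside at most $|D\cap I|+1$ blocks. If $X$ is the $Q$-expectation of $|D\cap I|$, Eq. (6.6) gives
$$
X=\sum_DQ(D)\sum_{k\in I\setminus D}r(D,k)\le CN^{-\delta}(X+1).
$$
Hence $X\to0$, as claimed.

Suppose next that $b\,\varepsilon<\theta$ on $[s',s'']$. We claim that now $Q(D\cap I=\emptyset)\to0$. In this case $\lambda_k\ge q_k\ge N^{-\theta+\delta}$ for $k\in I$. If $D\cap I=\emptyset$ and $k$ lies in the middle third of $I$, the numbers $j$, $n-j$ and $n$ in Eq. (6.6) all lie between $N/C$ and $N$. Thus $r(D,k)\ge N^{\delta-1}/C$ for these $k$, and
$$
1\ge Q\big(|D\cap I|=1\big)=\sum_{D:\ D\cap I=\emptyset}Q(D)\sum_{k\in I}r(D,k)\ge\frac{N^\delta}C\,Q(D\cap I=\emptyset),
$$
which proves the second claim.

With $\varrho$ as in Eq. (2.8), and for $0<s<1$, we have $b\,\varepsilon(s)>\theta$ if $|s-\frac12|<\varrho/2$, and $b\,\varepsilon(s)<\theta$ if $|s-\frac12|>\varrho/2$. Apply the first claim to compact subintervals of the former region, and the second to finite families of arbitrarily short intervals in the latter. It follows that, in probability, the largest block has size $\varrho N+o(N)$ and the second largest has size $o(N)$.

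Under the Ewens law on $S_n$, the decreasing cycle lengths divided by $n$ converge in distribution to $\mathrm{PD}(\theta)$ as $n\to\infty$ [32, Chapter 5]. If $\varrho>0$ we apply this to the largest block. All the remaining cycles, and all cycles if $\varrho=0$, have length $o(N)$. This proves **IV**.

## 7. Concluding remarks

We have applied the freezing trick to the scalar auxiliary operator on the full Weyl orbit of the equilibrium configuration. In this way the cycle type of the inverse-square interchange process is reduced to independent cuts and uniform permutations of blocks. The resulting formula (2.5) shows that the process has only finite cycles at every time. Together with the absence of percolation for $\alpha>2$ [19], this gives finite cycles for all the recurrent power laws $|x-y|^{-\alpha}$ on $\mathbb Z$. At $\alpha=2$ the threshold for percolation of the links is finite, while the threshold for infinite cycles is infinite.

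Several questions are left open. The cancellation in Section 3.3 and the triangular form (3.2) are specific to the rates (2.2). We expect the cycles to be finite for all rates comparable to $|x-y|^{-2}$, but we have not proved this, and the nearest-neighbour conjecture on $\mathbb Z^2$ lies outside the method. Equation (4.6) also gives no information on the spatial shape of a cycle. The probability that two given sites belong to the same cycle involves off-diagonal matrix elements of $e^{-t\mathcal D}$. For integer $\theta\ge2$, computing it amounts to finding the finite-temperature two-point function of the HS chain.
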